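# The stationary Boltzmann equation from the steady state of a hard-sphere gas under gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider deterministic hard spheres in a bounded three-dimensional domain under uniform gravity, exchanging particles with reservoirs at the boundary. The reservoirs need not be close to equilibrium. For a fixed, sufficiently large Knudsen number, we prove that the non-equilibrium steady state of the particle system converges in the Boltzmann–Grad limit to a solution of the stationary nonlinear Boltzmann equation. For smooth inflow the error is O(ε), where ε is the diameter of the spheres. Relaxation is exponential uniformly in ε, and propagation of chaos is uniform in time, so the limits t → ∞ and ε → 0 commute.

## 1. Introduction

### 1.1 The problem and previous results

The stationary Boltzmann equation is the standard description of a rarefied gas kept out of equilibrium by its boundary [11]. To derive it from mechanics, one must let t → ∞ in the particle system first, and only then take the Boltzmann–Grad limit. The known derivations for hard spheres do not give this.

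- Lanford [15] obtained the Boltzmann equation for short times.
- Illner and Pulvirenti [12] obtained it for all times for a rare cloud in vacuum. The cloud disperses, so there is no nontrivial steady state.
- Deng, Hani and Ma [7] reached any finite interval on which the Boltzmann solution is regular, in the absence of boundaries. See [8] for short-range potentials.
- With boundaries, Dolmaire [10] and Le Bihan [16] proved short-time results in a half-space and in a slab.

Steady states have been treated for other models. Caprino and Pulvirenti [3] derived a stationary Boltzmann equation for a one-dimensional model with random collisions. Caprino, Pulvirenti and Wagner [4] treated stochastic particle approximations of a regularised equation. Both results require a large mean free path. For the Lorentz gas, whose particles do not interact and whose kinetic equation is linear, see [17, 2].

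To my knowledge, the theorem below is the first derivation of the stationary nonlinear Boltzmann equation from a non-equilibrium steady state of deterministically interacting particles.

### 1.2 The model

Let Ω ⊂ ℝ³ be a bounded open set with C² boundary and inward unit normal n. Convexity is not assumed. Put
$$\Gamma=\{(x,v)\in\partial\Omega\times\mathbb R^3: v\cdot n(x)>0\}.$$
Fix a constant acceleration G ≠ 0, and choose the unit of time so that |G| ≤ 1. Let δ > 0 be the inverse Knudsen number. For 0 < ε ≤ 1 set
$$\mu=\delta\varepsilon^{-2}.$$

Spheres of diameter ε have their centres in Ω, and move by ẋ = v, v̇ = G between collisions. Two spheres with centres x and x + εω, where |ω| = 1, collide by the rule
$$v'=v+((v_*-v)\cdot\omega)\,\omega,\qquad v_*'=v_*-((v_*-v)\cdot\omega)\,\omega .$$
A sphere is removed when its centre reaches ∂Ω. Injections are attempted at the points of a Poisson process on ℝ × Γ with intensity
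$$\mu\, g(x,v)\,(v\cdot n)\,dt\,dS(x)\,dv .$$
An attempt is accepted unless it would create an overlap. There is no other randomness in the dynamics.

Write z = (x,v). The rescaled correlation functions are defined by F₀ = 1 and
$$\mathbb E\sum_{i_1,\dots,i_s\ \mathrm{distinct}}\varphi(z_{i_1}(t),\dots,z_{i_s}(t))=\mu^s\int\varphi\,F_s(t).$$
The *standard initial law* with profile f₀ is the Poisson process of intensity μf₀, conditioned to have no overlap. We assume that g and f₀ are measurable and that, for some β > 0,
$$0\le g,\ f_0\le e^{-\beta|v|^2}.\tag{1.1}$$
A bound $Be^{-\beta|v|^2}$ reduces to (1.1) on replacing (δ, g, f₀) by (Bδ, g/B, f₀/B).

Let $X=v\cdot\nabla_x+G\cdot\nabla_v$. The stationary Boltzmann equation is
$$Xf=\delta\,Q(f,f)\ \text{ in }\Omega\times\mathbb R^3,\qquad f|_\Gamma=g,\tag{1.2}$$
$$Q(f,f)=\iint((v_*-v)\cdot\omega)_+\,[f(x,v')f(x,v_*')-f(x,v)f(x,v_*)]\,d\omega\,dv_* .$$
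Solutions are understood in the mild sense: they satisfy the integrated equation along almost every characteristic.

### 1.3 Results

The weight w below is defined in (2.2). It does not depend on ε, and $w\le Ce^{-\beta|v|^2/4}$.

**Theorem 1.** *There is c = c(Ω,β) > 0 such that the following hold whenever δ ≤ c|G| and (1.1) is satisfied.*

**(a) Steady state.** *For each ε there is a unique absolutely continuous invariant law $\pi^\varepsilon$. It attracts every absolutely continuous initial law in total variation. Its correlation functions satisfy $F_s^\infty\le w^{\otimes s}$. For the standard initial law,*
$$|F_s(t)-F_s^\infty|\le e^{-|G|t/2}\,w^{\otimes s}\qquad(s\ge1,\ t\ge0).$$

**(b) Stationary Boltzmann–Grad limit.** *Problem (1.2) has a unique solution with $|f_\infty|\le w$. It is nonnegative, and for every s,*
$$\|F_s^\infty-f_\infty^{\otimes s}\|_{L^1}\to0\qquad(\varepsilon\to0).$$
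*If g extends to a C¹ function on ℝ⁶ with $|\nabla g|\le Le^{-\beta|v|^2}$, then*
$$\|F_s^\infty-f_\infty^{\otimes s}\|_{L^1}\le C_1^s\,\varepsilon,\qquad C_1=C_1(\Omega,\beta,G,L).$$
*In all cases, the mean stationary entry and exit rates, divided by μ, converge in L¹(dS dv) to $|v\cdot n|f_\infty$.*

**(c) Uniformity in time.** *Let f(t) be the unique solution bounded by w of $(\partial_t+X)f=\delta Q(f,f)$ with data f₀ and g. For the standard initial law and every s,*
$$\sup_{t\ge0}\|F_s(t)-f(t)^{\otimes s}\|_{L^1}\to0\qquad(\varepsilon\to0).$$

Taking s = 1, 2 in (b) gives a law of large numbers. For every bounded measurable φ, $\mu^{-1}\sum_i\varphi(z_i)\to\int\varphi f_\infty$ in $L^2(\pi^\varepsilon)$.

The reservoirs can also be tuned to act as thermal walls. For a temperature profile Θ on ∂Ω, put
$$M(x,v)=(2\pi\Theta(x)^2)^{-1}e^{-|v|^2/2\Theta(x)}.$$

**Theorem 2.** *Let Θ: ∂Ω → [Θ₋,Θ₊] be measurable, with arbitrary 0 < Θ₋ ≤ Θ₊ < ∞. For δ ≤ δ₁(Ω,G,Θ₋,Θ₊) there is a bounded j ≥ 0 with ∫j dS = 1 such that Theorem 1 applies to g = jM, and the limit satisfies the diffuse reflection condition*
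$$f_\infty(x,v)=M(x,v)\int_{u\cdot n<0}f_\infty(x,u)\,|u\cdot n|\,du\qquad\text{on }\Gamma .$$

**Scope.** The parameter δ stays fixed as ε → 0, so the full nonlinear collision term survives in the limit. Gravity may be weak, of the same order as δ, but it cannot vanish. I do not treat G = 0, small Knudsen numbers, or a closed system with a fixed number of particles.

### 1.4 Method

We work in the large-Knudsen regime studied by Kuo [14]. In a highly rarefied gas, memory is erased mainly at the boundary. One can therefore trace trajectories back to the wall, treat collisions as a perturbation of free molecular flow, and obtain the steady state as a long-time limit. Kuo does this for the kinetic equation. We do it for all equations of the BBGKY hierarchy at once, so that the boundary continually renews molecular chaos.

The main tool is a product weight that is a time-independent supersolution of the whole hierarchy, however many recollisions occur. It uses the monotonicity of $\sum x_i\cdot v_i$ at collisions, which also underlies [12]. Gravity removes slow particles, as it does for collisionless gases in [13]. The comparison with the Boltzmann–Enskog equation follows [18]. The restriction to configurations with no backward collisions is in the spirit of [9].

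## 2. Arcs, weights and the dynamics

Write γ = |G|, ⟨v⟩ = 1 + |v| and ν(v) = |v|² + γ. The assumption δ ≤ cγ gives
$$\delta\langle v\rangle\le 2c\,\nu(v).$$
Unless stated otherwise, constants C depend only on Ω and β. We decrease c finitely many times. Densities are extended by zero when a position lies outside $\overline\Omega$. Let $D_s$ be the open set of configurations of s spheres with centres in Ω and mutual distances greater than ε.

### 2.1 Arcs

An *arc* ξ is a maximal piece of a free trajectory in Ω. It has entry and exit times $t^{\rm in}$ and $t^{\rm out}$, and state ξ(t) at time t. We parametrise arcs by their entry data and put
$$d\xi=(v\cdot n)\,dt^{\rm in}\,dS\,dv .$$
Trajectories tangent to ∂Ω form a null set by Sard's theorem. Since the free flow preserves volume, the flux formula gives three facts.

- For fixed t, the map ξ ↦ ξ(t) carries dξ on $\{t^{\rm in}<t<t^{\rm out}\}$ to Lebesgue measure on Ω × ℝ³.
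- In terms of exit data, $d\xi=|v\cdot n|\,dt^{\rm out}dS\,dv$.
- Fix ξ. If $\xi_*$ has an incoming contact with ξ at time t, write ξ(t) = (x,v) and $\xi_*(t)=(x+\varepsilon\omega,v_*)$. Then
$$d\xi_*=\varepsilon^2\,|(v_*-v)\cdot\omega|\,dt\,d\omega\,dv_* .\tag{2.1}$$

Formula (2.1) also holds for outgoing contacts. Hence the *scattering map*, which sends two incoming arcs to the two outgoing arcs, preserves $d\xi\,d\xi_*$.

### 2.2 Weights

Let $R=1+\sup_\Omega|x|$ and set
$$b(x)=x+RG/\gamma,\qquad H(x,v)=\tfrac12|v|^2-G\cdot x .$$
Then b·G ≥ γ on $\overline\Omega$. Define
$$w=A\,e^{-\beta H+b\cdot v},\qquad \bar w=\bar A\,e^{-\beta H/2+b\cdot v}.\tag{2.2}$$
Choose A and Ā, depending only on Ω and β, so that
$$w\ge4e^{-\beta|v|^2},\qquad \bar w\ge\langle v\rangle^2w\qquad\text{on }\overline\Omega\times\mathbb R^3.$$
Both weights are bounded by $m(v)=Ce^{-\beta|v|^2/8}$.

Along free motion,
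$$XH=0,\qquad X(b\cdot v)=|v|^2+b\cdot G\ge\nu .$$
At a collision, ΣH is conserved and $\sum b(x_i)\cdot v_i$ increases by $\varepsilon|(v_*-v)\cdot\omega|$. So the product of the weights does not decrease at a collision.

Let Z(τ) be any trajectory of s hard spheres in Ω. Put $W(\tau)=w^{\otimes s}(Z(\tau))$ and $\nu_s=\sum_i\nu(v_i)$. Between collisions W′ ≥ ν_sW, and the jumps of W are nonnegative. Therefore, for 0 ≤ λ ≤ γ/2,
$$\frac12\int_\sigma^te^{-\lambda\tau}\nu_sW\,d\tau\le e^{-\lambda t}W(t)-e^{-\lambda\sigma}W(\sigma).\tag{2.3}$$
When λ = 0, the factor ½ may be omitted.

For a function U of s + 1 states and Z = (z₁,…,z_s), define
$$\mathcal C_i^+U(Z)=\iint((v_*-v_i)\cdot\omega)_+\,U\big(\dots,(x_i,v_i'),\dots,(x_i+\varepsilon\omega,v_*')\big)\,d\omega\,dv_*,$$
$$\mathcal C_i^-U(Z)=\iint((v_*-v_i)\cdot\omega)_-\,U\big(Z,(x_i+\varepsilon\omega,v_*)\big)\,d\omega\,dv_*,$$
where $r_-=\max(-r,0)$. Put $\mathcal C=\sum_{i\le s}(\mathcal C_i^+-\mathcal C_i^-)$. In both integrals, U is evaluated where the pair (i, s+1) is incoming. Monotonicity at collisions gives
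$$\mathcal C_i^\pm w^{\otimes(s+1)}\le w^{\otimes s}\int\pi|v_*-v_i|\,m(v_*)\,dv_*\le C\langle v_i\rangle\,w^{\otimes s}.\tag{2.4}$$
Both (2.3) and (2.4) also hold for $\bar w$.

### 2.3 The dynamics

Call an initial law *admissible* if $F_s(0)\le w^{\otimes s}$ for all s. For the standard initial law, on $D_s$,
$$F_s(0,Z)=f_0^{\otimes s}(Z)\;\mathbb P(\text{no centre lies within }\varepsilon\text{ of any of }x_1,\dots,x_s).$$
So this law is admissible. Since με³ = δε, a union bound gives
$$|F_s(0)-f_0^{\otimes s}|\le C\delta\varepsilon\,s\,w^{\otimes s}\quad\text{on }D_s.\tag{2.5}$$

We use Alexander's theorem [1, 5]. For almost every configuration of finitely many hard spheres in ℝ³, the flow exists for all positive and negative times. Its collisions are locally finite in number, binary, non-grazing and non-simultaneous. In a freely falling frame, the theorem applies under uniform gravity.

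**Lemma 3.** *For an absolutely continuous initial law, the dynamics is almost surely well defined and its law stays absolutely continuous. Entries, exits and collisions are transversal, occur at distinct times, and are locally finite in number. For an admissible initial law,*
$$F_s(t)\le e^{C\mu(1+t)}\,w^{\otimes s}.\tag{2.6}$$

*Proof.* Fix T. The initial particles and the attempts in [0,T] form a finite tuple of arcs with an absolutely continuous law. Discard the null set of tuples for which one of the following happens:

- there is a tangency;
- two entry, exit or contact times coincide;
- at a rational time, some subfamily lies in Alexander's exceptional set.

Discard also its preimages under the countably many finite compositions of scattering maps. For a remaining tuple, each boundary event is followed by an interval of free motion. This interval contains a rational time, so Alexander's theorem applies until the next boundary event. Each particle has at most two boundary events. This constructs the dynamics.

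Call the first arc of each particle present during [0,T] its *input*, and its last arc its *output*. Give finite sets of arcs the measure $\sum_Nd\xi_1\cdots d\xi_N/N!$. The map from the set of inputs to the set of outputs is injective, by time reversal. It is piecewise a composition of scattering maps, so it preserves measure. Absolute continuity follows.

Now let the initial law be admissible. Its density on s-particle configurations is at most $\mu^sF_s(0)$. Given the initial configuration, the density of the set of accepted injections is at most ∏μg, the factorial moment density of the attempts. Thus the inputs have density at most ∏μw, with w evaluated at the first state of each particle.

By §2.2, this product is at most the corresponding product over the last states. So the outputs have density at most $\prod\mu\hat w(\xi)$, where $\hat w(\xi)=w(\xi(\min(T,t^{\rm out})))$. Over the arcs that meet [0,T] we have $\int\hat w\,d\xi\le C(1+T)$. Integrating out all but s outputs gives (2.6) at t = T. ∎

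The bound (2.6) is used only to show that certain suprema are finite.

## 3. The hierarchy

The hierarchy evaluates $F_s$ on collision surfaces. We first choose versions of $F_s$ for which this is meaningful. Assume that the initial law is admissible.

A *flight* is a maximal collision-free piece of one particle's trajectory in t ≥ 0. It lies on an arc. An *s-bundle* is an ordered s-tuple of flights of distinct particles whose common time interval (τ₋,τ₊) is nonempty. Let $\kappa_s$ be $\mu^{-s}$ times the mean measure of the points (ξ,τ₋,τ₊), where now ξ = (ξ₁,…,ξ_s).

For rational q > 0, the restriction of $\kappa_s$ to {τ₋ < q ≤ τ₊} is finite, with ξ-marginal $F_s(q,\xi(q))\,d\xi$. These sets cover all bundles. We may therefore disintegrate $\kappa_s=d\xi\,\kappa_s^\xi(d\tau_-,d\tau_+)$ and define
$$F_s(t,\xi)=\kappa_s^\xi(\tau_-<t\le\tau_+),\qquad F_s(t+,\xi)=\kappa_s^\xi(\tau_-\le t<\tau_+).$$
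For each t > 0 this is a version of the correlation function. We also write it as $F_s(t,Z)$, with Z = ξ(t).

**From now on, pointwise statements hold for almost every ξ and all t.** The bound (2.6) holds in this sense, by Fatou's lemma as q ↑ t. By (2.1), such statements about $F_{s+1}$ may be used inside time integrals of $\mathcal C_i^\pm F_{s+1}$.

Suppose that $\xi(\tau)\in D_s$ for τ slightly less than t. (Otherwise $F_s(t,\xi)=0$.) Let σ ≥ 0 be minimal such that $\xi(\tau)\in D_s$ on (σ,t).

**Lemma 4.** *We have*
$$F_s(t,\xi)=F_s(\sigma+,\xi)+\delta\int_\sigma^t\mathcal CF_{s+1}(\tau,\xi(\tau))\,d\tau .\tag{3.1}$$
*The first term on the right is given as follows.*

1. *If σ = 0, it is the initial correlation function at ξ(0).*
2. *If two spheres touch at time σ, it is $F_s(\sigma,\xi')$, where ξ′ is the precollisional tuple.*
3. *If sphere i enters at time σ with state $z_i$, and Z′ denotes the other s − 1 states at that time, it is*
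$$g(z_i)\sum_{k\ge0}\frac{(-\mu)^k}{k!}\int_{(B(x_i,\varepsilon)\times\mathbb R^3)^k}F_{s-1+k}(\sigma,Z',Y)\,dY.\tag{3.2}$$

*Proof.* Integrate the identity
$$1_{\tau_-<t\le\tau_+}=1_{\tau_-\le\sigma<\tau_+}+1_{\sigma<\tau_-<t}-1_{\sigma<\tau_+<t}$$
against $\kappa_s^\xi$. During (σ,t) the arcs ξ touch neither the boundary nor one another. So a bundle can begin or end there only when one of its members collides with a particle outside the bundle.

The s-bundles that end by such a collision of member i correspond bijectively to the (s+1)-bundles that last until the incoming contact time θ of arcs i and s + 1. The latter have mean density $\mu^{s+1}F_{s+1}(\theta,\xi,\xi_*)$. Integrate in $\xi_*$ using (2.1), and divide by $\mu^s$. Since με² = δ, the result is $\delta\,\mathcal C_i^-F_{s+1}\,d\tau\,d\xi$.

The s-bundles that begin by such a collision correspond in the same way to the (s+1)-bundles formed just before it. Scattering preserves measure, so they contribute $\delta\,\mathcal C_i^+F_{s+1}\,d\tau\,d\xi$. All terms are finite by (2.4) and (2.6). This proves (3.1).

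Case 1 is the definition. In case 2, a bundle present just after σ began with the collision of the two touching spheres. Undoing this collision is a bijection of bundles, and it preserves dξ.

In case 3, the bundle began with an accepted injection. The configuration just before σ depends only on the initial state and on earlier attempts. Mecke's formula for Poisson processes therefore gives the factor μg(z_i), times the mean density of the other s − 1 particles on the event $N_B=0$. Here $N_B$ is the number of centres in $B(x_i,\varepsilon)$. The tagged particles lie outside this ball, and $N_B$ is bounded by hard-core packing. Expanding $1_{N_B=0}=\sum_k(-1)^k\binom{N_B}{k}$ gives (3.2). ∎

If $|U_r|\le Kw^{\otimes r}$ for all r, then the terms with k ≥ 1 in (3.2), applied to U, have total size at most
$$K\,g(z_i)\,w^{\otimes(s-1)}(Z')\,(e^{C\delta\varepsilon}-1).\tag{3.3}$$
We take c so small that $e^{C\delta\varepsilon}\le2$.

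## 4. Uniform bounds and the steady state

**Proposition 5.** *Let F and F̃ come from two admissible initial laws. For all s ≥ 1 and t ≥ 0,*
$$F_s(t)\le w^{\otimes s},\qquad |F_s(t)-\tilde F_s(t)|\le e^{-\gamma t/2}\,w^{\otimes s}.$$

*Proof.* Take either (U,λ) = (F,0) or (U,λ) = (F − F̃, γ/2). In both cases U satisfies the linear relations of Lemma 4, and $|U_s(0)|\le w^{\otimes s}$. The component U₀ equals 1 in the first case and 0 in the second.

Fix T. Let K be the least constant such that
$$|U_s(t)|\le Ke^{-\lambda t}w^{\otimes s}\qquad(s\ge0,\ t\le T).$$
By (2.6), K is finite.

Let s ≥ 1. Starting at time t, follow the s spheres backwards through their mutual collisions. Stop at the time σ when one of them reaches ∂Ω, or at σ = 0 if none does. As in Lemma 3, outside a null set this trajectory has finitely many collisions, and Lemma 4 applies to each of its pieces. Let W be the product weight along it.

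By (2.4), for small c,
$$\delta|\mathcal CU_{s+1}(\tau)|\le\tfrac K4\,e^{-\lambda\tau}\nu_sW(\tau).$$
If σ = 0, then $|U_s(\sigma+)|\le W(0)$. If σ is an entry time, then (3.2), (3.3) and g ≤ w/4 give $|U_s(\sigma+)|\le\frac K2e^{-\lambda\sigma}W(\sigma)$.

Put K′ = max(1, K/2). Sum (3.1) over the pieces of the trajectory and use (2.3):
$$|U_s(t)|\le K'e^{-\lambda\sigma}W(\sigma)+\tfrac K2\big(e^{-\lambda t}W(t)-e^{-\lambda\sigma}W(\sigma)\big)\le K'e^{-\lambda t}W(t).$$
Hence K ≤ max(1, K/2), and so K ≤ 1. ∎

**Proof of Theorem 1(a).** We couple from the past. Let V = A₁ + H − b·v, with A₁ chosen so that V ≥ 1 on $\overline\Omega\times\mathbb R^3$. Then XV ≤ −ν ≤ −aV for some a = a(Ω,G) > 0. The sum $\mathcal V=\sum_iV(z_i)$ does not increase at collisions or exits. For a system started at time t₀,
$$\mathcal V(t)\le e^{-a(t-t_0)}\mathcal V(t_0)+Y(t),\qquad Y(t)=\sum_{t_k\le t}e^{-a(t-t_k)}V(x_k,v_k),$$
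where the sum runs over all attempts $(t_k,x_k,v_k)$.

The process Y is stationary and ergodic, with finite mean. For large ℓ, consider the events that $Y(-\ell)<e^{a\ell}/2$ and that there is no attempt in (−ℓ,0]. They are independent and have positive probability. Thus ℙ(Y(0) < ½) > 0. By ergodicity, there is almost surely a negative integer k with Y(k) < ½.

Start the system at time −t from any absolutely continuous law, independent of the attempts. With probability tending to 1 as t → ∞, we have −t < k and 𝒱(k) < 1. The system is then empty at time k. Its state at time 0 is therefore that of the system started empty at time k.

Hence the laws converge in total variation to a limit $\pi^\varepsilon$ that does not depend on the initial law. This limit is absolutely continuous and invariant, and it is the only such law.

Apply Proposition 5 to the empty initial state. Fatou's lemma gives $F_s^\infty\le w^{\otimes s}$, so $\pi^\varepsilon$ is admissible. The second estimate of Proposition 5 completes the proof. ∎

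## 5. The kinetic equations

For 0 ≤ ε ≤ 1 let $Q_\varepsilon(h,k)=\mathcal C(h\otimes k)$, with s = 1. This is the Boltzmann–Enskog operator, and Q₀ = Q. Write
$$\|u\|_*=\|\langle v\rangle u\|_{L^1(\mathbb R^6)},\qquad \Delta_\varepsilon(k)=\sup_{|y|\le\varepsilon}\|k(\cdot+y,\cdot)-k\|_* .$$
The map $(v,v_*)\mapsto(v',v_*')$ preserves Lebesgue measure and $|(v_*-v)\cdot\omega|$. So for |h|, |k| ≤ w,
$$\|Q_\varepsilon(h,h)-Q_0(k,k)\|_{L^1}\le C\|h-k\|_*+C\Delta_\varepsilon(k).\tag{5.1}$$
By continuity of translations in L¹, $\Delta_\varepsilon(k)\to0$ as ε → 0.

**Lemma 6.** *The equation $(\partial_t+X)h=\delta Q_\varepsilon(h,h)$ with data f₀ and g has a unique solution $h^\varepsilon(t)$ bounded by w. The stationary equation with inflow g has a unique solution $h^\varepsilon(\infty)$ bounded by w. Moreover,*
$$|h^\varepsilon(t)-h^\varepsilon(\infty)|\le4e^{-\gamma t/2}w,\qquad \lim_{\varepsilon\to0}\ \sup_{0\le t\le\infty}\|h^\varepsilon(t)-h^0(t)\|_{L^1}=0 .$$

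*Proof.* Let $\|h\|_w=\sup|h|/w$. By (2.4), for small c,
$$\delta|Q_\varepsilon(h,k)|\le\tfrac18\,\nu w\,\|h\|_w\|k\|_w .$$
The data are at most w/4, and ∫νw dτ along an arc is at most the final value of w. So in both problems the Duhamel map preserves the unit ball and has Lipschitz constant at most ¼ there. This gives existence and uniqueness. It also shows that the Picard iterates converge uniformly in ε and t.

Let $K=\sup_{t\le T}e^{\gamma t/2}\|h^\varepsilon(t)-h^\varepsilon(\infty)\|_w$. The difference vanishes on Γ and is initially at most 2w. Inequality (2.3) with s = 1 and λ = γ/2 gives K ≤ 2 + K/2. Hence K ≤ 4.

The Duhamel integral is bounded from $L^1([0,T];L^1)$ to $L^\infty([0,T];L^1)$. By (5.1), dominated convergence and induction, each Picard iterate converges in L¹ as ε → 0, uniformly on [0,T]. So does $h^\varepsilon$. The exponential estimate extends this to [0,∞]. ∎

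We write $f(t)=h^0(t)$ and $f_\infty=h^0(\infty)$.

We also need a stationary L¹ estimate. An arc has duration at most $C\gamma^{-1/2}$. Its length is at most 6 diam Ω, because each coordinate has at most two monotone pieces. Thus $\int\langle v\rangle\,d\tau\le C\gamma^{-1/2}$ along every arc.

Let Ω′ be Ω or Ω ∩ (Ω − y), and suppose that Xu = S in Ω′ × ℝ³. Integrating over the arcs of Ω′ gives
$$\gamma^{1/2}\|\langle v\rangle u\|_{L^1(\Omega'\times\mathbb R^3)}+\|u\|_{\rm out}\le C\big(\|u\|_{\rm in}+\|S\|_{L^1(\Omega'\times\mathbb R^3)}\big).\tag{5.2}$$
Here the entry and exit norms are those of L¹(|v·n| dS dv). Since $\delta\gamma^{-1/2}\le c$, a contribution $C\delta\|\langle v\rangle u\|_{L^1}$ to ‖S‖ can be absorbed on the left. With (5.1), this yields
$$\|h^\varepsilon(\infty)-f_\infty\|_*+\|h^\varepsilon(\infty)-f_\infty\|_{\rm out}\le C\Delta_\varepsilon(f_\infty).\tag{5.3}$$

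**Lemma 7.** *If $|\nabla g|\le Le^{-\beta|v|^2}$, then $\Delta_\varepsilon(f_\infty)\le C(\Omega,\beta,G,L)\,\varepsilon$.*

*Proof.* Let |y| ≤ 1, $u=f_\infty(\cdot+y,\cdot)-f_\infty$ and Ω′ = Ω ∩ (Ω − y). The region outside Ω′ contributes O(|y|) to $\|u\|_*$.

In Ω′ both functions solve the Boltzmann equation, and Q is local in x. By (5.2) it suffices to prove $\|u\|_{\rm in}=O(|y|)$. By symmetry, we need only consider entry points (x,v) ∈ Γ with $x+y\in\overline\Omega$. Put p = v·n(x).

Choose a C² function ρ with bounded first and second derivatives such that Ω = {ρ > 0} and ∇ρ = n on ∂Ω. Taylor's formula gives, for 0 ≤ τ ≤ 1,
$$\rho\big(x+y-\tau v+\tfrac12\tau^2G\big)\le C_2|y|-\tau p+C_2\tau^2\langle v\rangle^2 .$$

Velocities with $p\le3C_2\langle v\rangle|y|^{1/2}$ contribute O(|y|) to ∫p|u| dv, because |u| ≤ 2m.

For the other velocities put τ₁ = 3C₂|y|/p, which is at most 1. The right-hand side above is negative at τ = τ₁. So the backward characteristic from (x+y,v) reaches Γ within time τ₁, at distance at most |y| + Cτ₁⟨v⟩ from (x,v). The bound on ∇g and the mild equation now give
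$$p\,|u(x,v)|=p\,|f_\infty(x+y,v)-g(x,v)|\le C(1+L)\,|y|\,e^{-\beta|v|^2/16}.$$
Integration over Γ finishes the proof. ∎

## 6. Propagation of chaos for all times

Let $\mathcal G_s$ be the set of configurations whose backward free trajectories never touch:
$$|x_i-x_j-\tau(v_i-v_j)|>\varepsilon\qquad\text{for all }\tau>0,\ i\ne j .$$
This property is preserved by the backward free flow and by deleting a particle. Set
$$P_s=s+\sum_{i<j}|v_i-v_j|^{-1}.$$
Relative velocities are constant along the free flow, so $P_s$ is constant too.

**Proposition 8.** *For the standard initial law, all s ≥ 1 and all t ≥ 0,*
$$|F_s(t)-h^\varepsilon(t)^{\otimes s}|\le C\delta\varepsilon\,P_s\,\bar w^{\otimes s}\qquad\text{on }\mathcal G_s .$$

The proof uses two collision estimates. Put $\eta_{ij}=\min(1,\,2\varepsilon/|x_i-x_j|)$.

**Lemma 9.** *For $Z\in\mathcal G_s$,*
$$\mathcal C_i^\pm\big(P_{s+1}\bar w^{\otimes(s+1)}\big)\le C\langle v_i\rangle\,P_s\,\bar w^{\otimes s},\tag{6.1}$$
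$$\mathcal C_i^\pm\big(1_{\mathcal G_{s+1}^c}\,w^{\otimes(s+1)}\big)\le C\sum_{j\ne i}\eta_{ij}^{3/2}\;\bar w^{\otimes s}.\tag{6.2}$$

*Proof.* The measure $((v_*-v)\cdot\omega)_+d\omega$ has mass $\pi|v-v_*|$. Under it, each of v′ and $v_*'$ is uniformly distributed on the sphere with diameter $[v,v_*]$. Let u′ denote either of them. For every point u and every line Λ,
$$\int((v_*-v)\cdot\omega)_+\,|u'-u|^{-1}\,d\omega\le2\pi,\tag{6.3}$$
$$\int((v_*-v)\cdot\omega)_+\,1_{\operatorname{dist}(u',\Lambda)\le r}\,d\omega\le Cr^{3/2}|v-v_*|^{-1/2}.\tag{6.4}$$

Estimate (6.3) is Newton's theorem: the mean of $|\cdot-u|^{-1}$ over a sphere is at most the reciprocal of its radius.

For (6.4), by scaling it suffices to show that a cylinder of radius r ≤ 1/8 cuts area O(r^{3/2}) from the unit sphere. Project along its axis. Surface measure becomes the density $2(1-|y|^2)^{-1/2}$ on the unit disc. A disc of radius r centred in {|y| ≤ ½} has mass O(r²). Any other disc of radius r lies in a sector of angle O(r) and in an annulus of width 2r. Its mass is therefore O(r·r^{1/2}).

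As in (2.4), the product weight in each integrand of (6.1) and (6.2) is at most the corresponding s-particle weight times $m(v_*)$.

*Proof of (6.1).* In the gain term,
$$P_{s+1}\le2P_s+|v_i-v_*|^{-1}+\sum_{j\ne i}\big(|v_i'-v_j|^{-1}+|v_*'-v_j|^{-1}\big).$$
Each of the last 2s − 1 terms contributes at most $2\pi\|m\|_{L^1}\bar w^{\otimes s}$, by (6.3). In the loss term,
$$P_{s+1}=P_s+1+\sum_j|v_*-v_j|^{-1},\qquad\int\frac{|v_*-v_i|}{|v_*-v_j|}\,m(v_*)\,dv_*\le C\langle v_i\rangle .$$
Since s ≤ P_s, (6.1) follows.

*Proof of (6.2).* The pair (i, s+1) is incoming, so it separates backwards in time. Pairs whose states are unchanged never touch, because $Z\in\mathcal G_s$.

So if the enlarged configuration lies outside $\mathcal G_{s+1}$, a sphere with a new velocity u meets some sphere j ≠ i, j ≤ s, backwards in time. Here $u\in\{v_i',v_*'\}$ in the gain term and $u=v_*$ in the loss term. The centre of that sphere is within ε of $x_i$. Hence, for some τ > 0,
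$$|x_i-x_j-\tau(u-v_j)|\le2\varepsilon .$$
It follows that the distance from u to the line $v_j+\mathbb R(x_i-x_j)$ is at most
$$\eta_{ij}|u-v_j|\le\eta_{ij}(|v_i|+|v_j|+|v_*|).$$

For the gain term, apply (6.4) and integrate against $m(v_*)$. The result is at most $C\eta_{ij}^{3/2}\langle v_i\rangle^2\langle v_j\rangle^2w^{\otimes s}$.

For the loss term, the relevant $v_*$ in the shell $k-1\le|v_*|<k$ occupy volume at most $Ck\,\eta_{ij}^2(|v_j|+k)^2$. Summing over k gives at most $C\eta_{ij}^2\langle v_i\rangle\langle v_j\rangle^2w^{\otimes s}$.

Since $\langle v\rangle^2w\le\bar w$, (6.2) follows. ∎

**Proof of Proposition 8.** Put $E_s=F_s-(h^\varepsilon)^{\otimes s}$, so that E₀ = 0. By Proposition 5 and Lemma 6, $|E_s|\le2w^{\otimes s}$. Let K be the least constant such that
$$|E_s(t)|\le KP_s\bar w^{\otimes s}\quad\text{on }\mathcal G_s,\qquad s\ge1,\ t\ge0.$$
Then K ≤ 2.

By the product rule, the functions $(h^\varepsilon)^{\otimes s}$ satisfy (3.1). Hence so does E. For $\xi(t)\in\mathcal G_s$, the time σ in (3.1) is either 0 or an entry time. Write $\bar W(\tau)=\bar w^{\otimes s}(\xi(\tau))$, which is nondecreasing in τ.

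If σ = 0, we use (2.5). If σ is an entry time, then (3.2), (3.3) and Proposition 5 give
$$|E_s(\sigma+)|\le g(z_i)\big(|E_{s-1}(\sigma,Z')|+C\delta\varepsilon\,w^{\otimes(s-1)}(Z')\big).$$
Here $Z'\in\mathcal G_{s-1}$ and $g\le\bar w/4$. In both cases, therefore,
$$|E_s(\sigma+)|\le\big(\tfrac K4+C\delta\varepsilon\big)P_s\bar W(t).$$

Split the collision integral according to whether the enlarged configuration lies in $\mathcal G_{s+1}$. For small c, Lemma 9 gives
$$\delta|\mathcal CE_{s+1}(\tau)|\le\tfrac K4P_s\,\nu_s\bar W(\tau)+C\delta\,\bar W(t)\sum_{i<j}\eta_{ij}(\tau)^{3/2}.$$
By (2.3) with λ = 0, the first term integrates to at most $\frac K4P_s\bar W(t)$. For the second, relative motion is rectilinear, so
$$\int\eta_{ij}(\tau)^{3/2}\,d\tau\le\frac1{|v_i-v_j|}\int_{\mathbb R}\min\Big(1,\frac{2\varepsilon}{|\ell|}\Big)^{3/2}d\ell=\frac{12\,\varepsilon}{|v_i-v_j|}.$$
Thus the second term integrates to at most $C\delta\varepsilon P_s\bar W(t)$.

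Altogether K ≤ K/2 + Cδε, which proves the proposition. ∎

**Proof of Theorem 1(b) and (c).** We have $\int P_s\bar w^{\otimes s}\le C^s$. For fixed $x_j,v_i,v_j$, the pair (i,j) violates the condition defining $\mathcal G_s$ only if $x_i$ lies in a tube of radius ε. Hence $\int_{\mathcal G_s^c}w^{\otimes s}\le C^s\varepsilon^2$. Proposition 8 now gives
$$\sup_{t\ge0}\|F_s(t)-h^\varepsilon(t)^{\otimes s}\|_{L^1}\le C^s\varepsilon .\tag{6.5}$$
Also, for |h|, |k| ≤ w, we have $\|h^{\otimes s}-k^{\otimes s}\|_{L^1}\le C^s\|h-k\|_{L^1}$. Together with Lemma 6, this proves (c).

Let t → ∞ in (6.5), using part (a) and Lemma 6. Then (5.3) gives
$$\|F_s^\infty-f_\infty^{\otimes s}\|_{L^1}\le C^s\big(\varepsilon+\Delta_\varepsilon(f_\infty)\big).$$
This proves the convergence in (b), and shows that $f_\infty\ge0$. Lemma 7 gives the rate.

It remains to treat the boundary rates. Let F̃ be the correlation functions of the process started from $\pi^\varepsilon$, in the versions of §3. By (3.2) and (3.3) with s = 1, the entry rate is μ(1 + O(δε)) g v·n.

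The exit rate is $\mu\tilde F_1(t^{\rm out},\xi)\,|v\cdot n|$. The set $\mathcal G_1$ imposes no restriction. So Propositions 5 and 8 and Lemma 6 give
$$\big|\tilde F_1(t^{\rm out},\xi)-h^\varepsilon(\infty,\xi(t^{\rm out}))\big|\le C\big(\varepsilon+e^{-\gamma t^{\rm out}/2}\big)\bar w .$$
The exit rate does not depend on time, so we may let $t^{\rm out}\to\infty$. Estimate (5.3) completes the proof. ∎

## 7. Proof of Theorem 2

As in [14], we reduce the wall condition to an equation for the boundary flux. In this section constants may depend on G, Θ₋ and Θ₊. For B > 0 let
$$\mathcal J=\Big\{j\in L^1(\partial\Omega):\ 0\le j\le B,\ \int j\,dS=1\Big\}.$$
Take β = 1/(2Θ₊). If δ is small in terms of B, the preceding results apply to g = jM for every j ∈ 𝒥, after the rescaling described below (1.1). Call the stationary solution $f_j$, and put
$$\Psi j(x)=\int_{v\cdot n<0}f_j(x,v)\,|v\cdot n|\,dv .$$
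We need a fixed point of Ψ.

We have Ψj ≥ 0. Since $\int_{v\cdot n>0}M\,v\cdot n\,dv=1$ and ∫Q(f,f) dv = 0, we also have ∫Ψj dS = 1.

The exit value of $f_j$ on an arc is its entry value plus $\delta\int Q(f_j,f_j)\,d\tau$. Accordingly, write Ψ = 𝒦 + 𝒩. Here 𝒦 is the linear free-flight operator, which is bounded on L¹. Estimates (2.3), (2.4), (5.1) and (5.2) give
$$\|\mathcal Nj\|_\infty\le C_B\,\delta,\qquad\|\mathcal Nj-\mathcal Nj'\|_{L^1}\le C_B\,\delta\,\|j-j'\|_{L^1}.$$

Next we bound the kernel of 𝒦. An arc from y ∈ ∂Ω to x ∈ ∂Ω of duration τ has entry and exit velocities
$$u=\frac{x-y}\tau-\frac{\tau G}2,\qquad v=\frac{x-y}\tau+\frac{\tau G}2 .$$
The Jacobian of (y,τ) ↦ v is $|u\cdot n(y)|\,\tau^{-3}$. Put r = |x − y|. Since ∂Ω is C², both |u·n(y)| and |v·n(x)| are at most C(r²/τ + τ). Also $M(y,u)\le Ce^{-c'(r^2/\tau^2+\tau^2)}$ for some c′ > 0. So the kernel of 𝒦 is at most
$$C\int_0^\infty\Big(\frac{r^4}{\tau^5}+\frac1\tau\Big)e^{-c'(r^2/\tau^2+\tau^2)}\,d\tau\le C(1+|\log r|).$$

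Thus 𝒦 is Hilbert–Schmidt on L²(∂Ω), and 𝒦𝒥 is relatively compact in L¹. Moreover, for j ∈ 𝒥,
$$\|\mathcal Kj\|_\infty\le C\|j\|_{L^2}\le CB^{1/2},$$
with C independent of B.

Choose B so large that 𝒥 is nonempty and $CB^{1/2}+1\le B$. Then choose δ₁ so small that, in addition, $C_B\delta_1\le\frac12$. Now Ψ maps the closed, bounded, convex set 𝒥 ⊂ L¹ into itself. It is the sum of a continuous compact map and a strict contraction. Darbo's theorem [6] states that such a map has a fixed point. The identity Ψj = j is the diffuse reflection condition. ∎

## References

1. R. K. Alexander, *The infinite hard sphere system*, PhD thesis, Berkeley, 1975.
2. G. Basile, A. Nota, F. Pezzotti, M. Pulvirenti, Derivation of the Fick's law for the Lorentz model in a low density regime, *Comm. Math. Phys.* 336 (2015); arXiv:1404.4186.
3. S. Caprino, M. Pulvirenti, The Boltzmann–Grad limit for a one-dimensional Boltzmann equation in a stationary state, *Comm. Math. Phys.* 177 (1996), 63–81.
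4. S. Caprino, M. Pulvirenti, W. Wagner, Stationary particle systems approximating stationary solutions to the Boltzmann equation, *SIAM J. Math. Anal.* 29 (1998).
5. C. Cercignani, R. Illner, M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.
6. G. Darbo, Punti uniti in trasformazioni a codominio non compatto, *Rend. Sem. Mat. Univ. Padova* 24 (1955).
7. Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
8. Y. Deng, N. Jiang, Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.
9. R. Denlinger, The propagation of chaos for a rarefied gas of hard spheres in the whole space, *Arch. Ration. Mech. Anal.* 229 (2018).
10. T. Dolmaire, About Lanford's theorem in the half-space with specular reflection, arXiv:2102.05513.
11. R. Esposito, R. Marra, Stationary non equilibrium states in kinetic theory, *J. Stat. Phys.* 180 (2020), 773–809.
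12. R. Illner, M. Pulvirenti, Global validity of the Boltzmann equation for two- and three-dimensional rare gas in vacuum: erratum and improved result, *Comm. Math. Phys.* 121 (1989).
13. J. Jin, C. Kim, Exponential mixing of Vlasov equations under the effect of gravity and boundary, *J. Differential Equations* (2023).
14. H.-W. Kuo, Equilibrating effect of Maxwell-type boundary condition in highly rarefied gas, arXiv:1505.02071.
15. O. E. Lanford III, Time evolution of large classical systems, *Lecture Notes in Physics* 38, Springer, 1975.
16. C. Le Bihan, Boltzmann–Grad limit of a hard sphere system in a box with diffusive boundary conditions, arXiv:2104.04354.
17. J. L. Lebowitz, H. Spohn, Transport properties of the Lorentz gas: Fourier's law, *J. Stat. Phys.* 19 (1978).
18. M. Pulvirenti, S. Simonella, The Boltzmann–Grad limit of a hard sphere system: analysis of the correlation error, *Invent. Math.* 207 (2017); arXiv:1405.4676.
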